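\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Tile}{\mathrm{Tile}}
\newcommand{\Prob}{\mathrm{Prob}}

\begin{document}

\title{Limit periodic tilings and discrete spectrum for translational tiles in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
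We show that a finite set that tiles $\Z^{3}$ by translations also tiles it along a limit periodic set with pure point diffraction. In particular its space of tilings carries an ergodic measure $\mu$ with discrete spectrum, and is $\mu$-mean equicontinuous. The same holds for multiple tilings, and for the groups $\Z^{2}\times G_{0}$ with $G_{0}$ finite. The periodic tiling conjecture is false in $\Z^3$ and in some of these groups, so limit periodic cannot be replaced by periodic. For the proof we introduce hyperplane fields. We reduce the tiling equation to a pointwise constraint on such fields, and we show that every constraint of this kind that has a stationary solution has a limit periodic one. The case of $\Z^{d}$ with $d\geq4$ remains open.
\end{abstract}

\tableofcontents

\bigskip

Let $F$ be a finite subset of $\Z^{d}$. A set $A\subset\Z^{d}$ is a \emph{tiling} by $F$ if the translates $F+b$, $b\in A$, cover every point exactly once. The tilings form a compact space on which $\Z^{d}$ acts, and one can ask how much order this dynamical system is obliged to contain. The strongest form of order is a periodic point. The form of order that corresponds to quasicrystals is an ergodic measure $\mu$ with discrete spectrum. Garc\'{\i}a-Ramos and Marcus \cite{GM}, extending \cite{GR}, proved that for abelian actions this is equivalent to \emph{$\mu$-mean equicontinuity}: on compact sets of measure arbitrarily close to one, nearby points have orbits that are close on average. Their theorem recognizes quasicrystalline order when it is present. Here we find a setting in which it cannot be avoided.

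The periodic tiling conjecture (see \cite{LW}) predicted that a set that tiles also tiles periodically. Bhattacharya proved it for $\Z^{2}$ \cite{Bh}. Greenfeld and Tao disproved it for $\Z^{2}\times G_{0}$, with $G_{0}$ a suitable finite abelian group, and for $\Z^{d}$ with $d$ large \cite{GT2}. They also showed that tileability is undecidable in the groups $\Z^{2}\times G_{0}$ \cite{GT3}. A counterexample in $\Z^{3}$ appeared recently \cite{OA}. So a single tile can force aperiodicity, and it can encode computation. A set of Wang tiles can do much more. It can force weak mixing \cite{Mo}, and it can keep all of its tilings far from every periodic configuration \cite{DRS}. The tilings built by Greenfeld and Tao, on the other hand, are $p$-adically almost periodic. This leaves the question of whether a single tile can force anything less ordered than a quasicrystal.

We prove that in $\Z^{3}$ and in $\Z^{2}\times G_{0}$ it cannot. \emph{Every tile of one of these groups tiles the profinite completion of the group with a measurable set of translations} (Theorem \ref{main}). Cutting this set along a typical orbit gives a tiling that has pure point diffraction and can be approximated in density, as closely as we like, by periodic sets (Corollary \ref{quasi}). To our knowledge no substitute for the periodic tiling conjecture was known for arbitrary tiles of these groups.

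\bigskip The main notion in the proof is that of a \emph{hyperplane field}. This is a torus valued function that is polynomial along each hyperplane of a parallel family, and may vary arbitrarily from one hyperplane to the next. We modify a tiling of $\Z^{3}$, along lines, until it is a function of finitely many hyperplane fields. Fields with different directions are independent over the nilfactor of the system. We then remove the irrational part of that factor by dilating, and we use an extreme point argument to show that this process leaves only a profinite rotation.

Several ingredients are borrowed. The dilation lemma is due to Tijdeman \cite{Ti} and has been extended in \cite{Bh,KS,GT1}. Its use on spectral measures, and the observation that line averages of a tiling satisfy difference equations modulo one, come from \cite{Bh} and \cite{GT1}. Splitting solutions of such equations by direction is in the spirit of Kari and Szabados \cite{KS}. Dilations of stationary processes are studied in \cite{Fr}. Nilmanifolds are used to control recurrence along residue classes in \cite{Fr,GHSWY}, and induction along horizontal characters is a standard technique \cite{Le,GrT}. We quote two deep results: the Host--Kra structure theorem and the Tao--Ziegler concatenation theorem.

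\bigskip Section \ref{measure} concerns measure preserving systems. There we prove the independence of hyperplane fields and reduce tilings of $\Z^{3}$ to them. Section \ref{topological} collects facts about compact sets of configurations that are closed under dilation. In Section \ref{hybrid} we put invariant measures on such sets. We construct limit periodic solutions of constraints on hyperplane fields, in any dimension (Theorem \ref{fields}), and we deduce the tiling theorem. Section \ref{final} gives the consequences for diffraction and mean equicontinuity, and says what is left open.

\bigskip We write $\T=\R/\Z$. We let $\widehat{\Z}$ be the group of profinite integers, $K=K_{d}=\widehat{\Z}^{d}$, and $m$ the Haar probability measure of $K$. The group $\Z^{d}$ acts on $K$ by translation, and this action is uniquely ergodic. Characters of $\Z^{d}$ of finite order are identified with continuous characters of $K$. A subgroup $V\subset\Z^{d}$ is \textbf{primitive} if $\Z^{d}/V$ is torsion free, and a \textbf{hyperplane} is a primitive subgroup of rank $d-1$.

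A \textbf{system} is an ergodic measure preserving $\Z^{d}$-action $(X,\mu,T)$ on a standard probability space, together with a factor map $z:X\rightarrow K$. Identities between functions on $X$ are meant almost everywhere, and $\Delta_{h}\theta:=\theta\circ T^{h}-\theta$.

\begin{definition}
Let $\G$ be a finitely generated abelian group, $F\subset\G$ finite and $k\geq1$. A set $A\subset\G$ is a \textbf{tiling by $F$ of level $k$} if $\sum_{n\in F}1_{A}(b-n)=k$ for every $b\in\G$. We denote the compact space of these tilings by $\Tile_{k}(F)$.

A set $A\subset\G$ is \textbf{limit periodic} if for every $\varepsilon>0$ there is a set $B$, invariant under a subgroup of finite index, such that $A\bigtriangleup B$ has upper density less than $\varepsilon$ along centered cubes.
\end{definition}

\section{Measure theoretic results}\label{measure}

\subsection{Hyperplane fields}

\begin{definition}
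Let $X$ be a system and $P$ a hyperplane. A measurable function $\theta:X\rightarrow\T^{l}$ is a \textbf{$P$-field} if there are $N,D\geq1$ such that
\[
\Delta_{h_{1}}\cdots\Delta_{h_{D}}\theta=0\quad\text{for all }h_{1},\dots,h_{D}\in NP.
\]
A \textbf{hyperplane field} is a $P$-field for some $P$.
\end{definition}

A bounded complex function that is invariant under a subgroup of rank $d-1$ will be regarded as a hyperplane field, by embedding its range in $\T^{2}$.

We recall the box seminorms \cite{Ho,TZ}. For subgroups $H_{1},\dots,H_{s}$ of $\Z^{d}$ and $f\in L^{\infty}(X)$, the number $\Vert f\Vert_{H_{1}}$ is the $L^{2}$ norm of the projection of $f$ on the $H_{1}$-invariant functions, and
\begin{equation}\label{box}
\Vert f\Vert_{H_{1},\dots,H_{s}}^{2^{s}}:=\E_{h\in H_{s}}\Vert\overline{f}\cdot f\circ T^{h}\Vert_{H_{1},\dots,H_{s-1}}^{2^{s-1}},
\end{equation}
where $\E_{h}$ is the limit of averages along a F\o lner sequence. The seminorm does not depend on the order of the list $\mathbf{H}=(H_{1},\dots,H_{s})$, and it does not decrease when a subgroup is added to the list. The dual functions of the seminorm generate an invariant $\sigma$-algebra $\cZ(\mathbf{H})$, and $\Vert f\Vert_{\mathbf{H}}=0$ if and only if $\E(f|\cZ(\mathbf{H}))=0$. So $\cZ(\mathbf{H})$ grows with the list.

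\begin{theorem}[Tao and Ziegler \cite{TZ}]\label{concat}
For any two lists of subgroups,
\[
\cZ(H_{1},\dots,H_{s})\cap\cZ(H_{1}',\dots,H_{t}')\subset\cZ\big((H_{i}+H_{j}')_{i\leq s,\,j\leq t}\big).
\]
\end{theorem}

\begin{definition}
The \textbf{nilfactor} $\cN$ of $X$ is the join of the $\sigma$-algebras $\cZ(\Z^{d},\dots,\Z^{d})$, over lists of every length.
\end{definition}

Eigenfunctions are $\cN$-measurable, so $z$ is $\cN$-measurable. The terms averaged in (\ref{box}) are non-negative. Hence, for $s\geq2$, replacing $H_{s}$ by a subgroup of finite index multiplies (\ref{box}) by at most the index. By symmetry, $\cZ(\mathbf{H})\subset\cN$ whenever all the subgroups in $\mathbf{H}$ have finite index in $\Z^{d}$.

\begin{proposition}\label{indep}
Let $P_{1},\dots,P_{t}$ be distinct hyperplanes and let $\theta_{i}$ be a $P_{i}$-field. Then $\theta_{1},\dots,\theta_{t}$ are conditionally independent given $\cN$.
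\end{proposition}

\begin{proof}
Choose $N,D$ that work for all the fields, and let $\mathbf{H}_{i}$ be the list made of $D$ copies of $NP_{i}$. If $u$ is a character composed with $\theta_{i}$, then $\left\vert \int f\overline{u}\,d\mu\right\vert \leq\Vert f\overline{u}\Vert_{\mathbf{H}_{i}}=\Vert f\Vert_{\mathbf{H}_{i}}$ for every bounded $f$. Thus $u$, and hence $\theta_{i}$, is $\cZ(\mathbf{H}_{i})$-measurable.

Next let $\cY$ be an invariant $\sigma$-algebra and $f$ a bounded $\cZ(\mathbf{H})$-measurable function. We claim that $f':=\E(f|\cY)$ is $\cZ(\mathbf{H})$-measurable. The factor $\cY$ has its own $\sigma$-algebra $\cZ_{\cY}(\mathbf{H})\subset\cZ(\mathbf{H})$. The function $w:=f'-\E(f'|\cZ_{\cY}(\mathbf{H}))$ is $\cY$-measurable and has seminorm zero. So $\Vert w\Vert_{2}^{2}=\langle f',w\rangle=\langle f,w\rangle=0$, as claimed.

Let $\cY_{s}$ be the $\sigma$-algebra of the list formed by $\mathbf{H}_{2},\dots,\mathbf{H}_{t}$ and $s$ copies of $\Z^{d}$. Let $f_{i}$ be a bounded function of $\theta_{i}$. By the claim, $\E(f_{1}|\cY_{s})$ is measurable for $\cZ(\mathbf{H}_{1})\cap\cY_{s}$. The groups $NP_{1}+NP_{i}$, $i\geq2$, have finite index, so by Theorem \ref{concat} this function is $\cN$-measurable. The $\cY_{s}$ increase to a $\sigma$-algebra $\cY\supset\cN$. Therefore $\E(f_{1}|\cY)=\E(f_{1}|\cN)$. Since $f_{2}\cdots f_{t}$ is $\cY$-measurable,
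\[
\E(f_{1}f_{2}\cdots f_{t}|\cN)=\E(f_{1}|\cN)\,\E(f_{2}\cdots f_{t}|\cN).
\]
The result follows by induction on $t$.
\end{proof}

In dimension three, hyperplane fields arise from the following lemma.

\begin{lemma}\label{split}
Let $X$ be a $\Z^{3}$-system, $v$ a primitive vector and $\theta:X\rightarrow\T$ a $v$-invariant function. Suppose that $\Delta_{h_{1}}\cdots\Delta_{h_{s}}\theta=0$, where no $h_{j}$ is parallel to $v$. Then, in some system extending $X$, we have $\theta=\sum_{P}\theta_{P}$. Here $P$ runs over finitely many hyperplanes containing $v$, and $\theta_{P}$ is a $v$-invariant $P$-field.
\end{lemma}

\begin{proof}
The group ring $\mathcal{R}$ of $\Z^{3}/\Z v\cong\Z^{2}$ is a unique factorization domain. Its dual group is $\T^{\Z^{3}/\Z v}$, on which it acts by shifts. For each hyperplane $P$ that contains $v$ and some $h_{j}$, let
\[
R_{P}:=\prod_{h_{j}\in P}(t^{h_{j}}-1)\in\mathcal{R}.
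\]
These elements are primitive polynomials whose Newton polygons are segments in different directions, so they are pairwise coprime. Hence the ideal generated by their product is $\bigcap_{P}(R_{P})$. Taking annihilators, we get $\ker\prod_{P}R_{P}=\sum_{P}\ker R_{P}$.

So for almost every $x$ there is a tuple $(\psi_{P})\in\prod_{P}\ker R_{P}$ with $\sum_{P}\psi_{P}(n)=\theta(T^{n}x)$ for all $n$. These tuples form a coset of a fixed compact group. Give this coset its Haar measure. We obtain a measure preserving extension of $X$, and we take an ergodic component of it.

Let $\theta_{P}:=\psi_{P}(0)$. If $h\in P\setminus\Z v$ is a common multiple, modulo $v$, of the $h_{j}\in P$, then $\Delta_{h}^{s}\theta_{P}=0$. Also $\Delta_{v}\theta_{P}=0$. So all $s$-fold differences of $\theta_{P}$ along $\Z v+\Z h$ vanish.
\end{proof}

\subsection{The spectrum of a tiling}

We include the short proof of the dilation lemma.

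\begin{lemma}\label{dilation}
Let $A\in\Tile_{k}(F)$, and let $r\geq1$ satisfy $r\equiv1\pmod{|F|!}$. Then $\sum_{n\in F}1_{A}(b-rn)=k$ for every $b\in\G$.
\end{lemma}

\begin{proof}
Let $f_{r}:=\sum_{n\in F}\delta_{rn}$. Suppose that $f_{r}\ast1_{A}=k$ and that $p>|F|$ is prime. Modulo $p$ we have $f_{rp}\equiv f_{r}^{\ast p}$, so $f_{rp}\ast1_{A}\equiv k|F|^{p-1}\equiv k$. Both sides lie in $[0,|F|]$, so they are equal. All the prime factors of the $r$ in the statement exceed $|F|$.
\end{proof}

A \textbf{torsion coset} is a set of characters of $\Z^{d}$ of the form
\[
C(V,\chi):=\{\xi:\xi=\chi\text{ on }V\},
\]
with $V$ primitive and $\chi$ of finite order. It is connected, of dimension $d-\operatorname{rank}V$. The intersection of two torsion cosets is a finite union of torsion cosets. We say that $f\in L^{2}(X)$ has \textbf{spectrum in} $S$ if its spectral measure is concentrated on $S$.

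For a non-zero finitely supported $\varphi:\Z^{d}\rightarrow\mathbb{C}$ and $q\geq1$ we define
\[
Z(\varphi,q):=\Big\{\xi:\sum_{n}\varphi(n)\xi(-rn)=0\text{ for all }r\geq1,\ r\equiv1\ (\mathrm{mod}\ q)\Big\}.
\]
If $\sum_{n}\varphi(n)f\circ T^{-rn}=0$ for all these $r$, then $f$ has spectrum in $Z(\varphi,q)$.

\begin{lemma}\label{cosets}
The set $Z(\varphi,q)$ is a finite union of torsion cosets of dimension less than $d$.
\end{lemma}

\begin{proof}
Let $\xi\in Z(\varphi,q)$, and partition the support of $\varphi$ according to the value of $\xi(n)^{q}$. Geometric progressions with distinct ratios are linearly independent. So the sum of $\varphi(n)\xi(-n)$ over each part is zero.

Let $V_{0}$ be generated by the differences of points in the same part. Every character that agrees with $\xi$ on $V_{0}$ belongs to $Z(\varphi,q)$, because its sums over the parts vanish for each $r\equiv1\pmod q$. These characters form a finite union of torsion cosets, since $\xi^{q}=1$ on $V_{0}$. There are only finitely many possible pairs $(V_{0},\xi|_{V_{0}})$. The dimension is less than $d$ because $\varphi\neq0$.
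\end{proof}

\begin{lemma}\label{decomp}
Let $X$ be a system.

$1)$ If $f\in L^{\infty}(X)$ has spectrum in $\bigcup_{i=1}^{s}C(V_{i},\chi_{i})$, then $f=\sum_{i}c_{i}\,\chi_{i}(z)$ with $c_{i}$ bounded and $V_{i}$-invariant.

$2)$ If $C(V,\chi)\subset Z(\varphi,q)$, and $c$ is bounded and $V$-invariant, then $f=c\,\chi(z)$ satisfies $\sum_{n}\varphi(n)f\circ T^{-n}=0$.
\end{lemma}

\begin{proof}
By the mean ergodic theorem, the spectral projection on $C(V_{i},\chi_{i})$ is $Q_{i}f=\E_{n\in V_{i}}\overline{\chi_{i}(n)}f\circ T^{n}$. It preserves $L^{\infty}$. For $1)$, take
\[
c_{i}:=\overline{\chi_{i}(z)}\,Q_{i}(1-Q_{i-1})\cdots(1-Q_{1})f.
\]
For $2)$, note that $f$ has spectrum in $C(V,\chi)$.
\end{proof}

\subsection{Tiling functions in dimension three}

In this subsection $F\subset\Z^{3}$, $\Tile_{k}(F)\neq\emptyset$ and $Z:=Z(1_{F},|F|!)$. A \textbf{tiling function} on a system $X$ is a measurable $a:X\rightarrow\{0,1\}$ with $\sum_{n\in F}a\circ T^{-n}=k$. Any ergodic measure on $K\times\Tile_{k}(F)$ provides one. By Lemma \ref{dilation}, the function $a-k/|F|$ has spectrum in $Z$.

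\begin{definition}
Let $V\subset\Z^{3}$ be a subgroup. A function on $X$ is \textbf{$V$-coded} if it is a bounded Borel function of finitely many $V$-invariant hyperplane fields whose hyperplanes contain $V$. Constants are $V$-coded for every $V$.
\end{definition}

\begin{proposition}\label{structure}
There is a system with a tiling function of the form
\begin{equation}\label{form}
a=\frac{k}{|F|}+\sum_{i=1}^{s}c_{i}\,\chi_{i}(z),
\end{equation}
where $C(V_{i},\chi_{i})\subset Z$ and $c_{i}$ is $V_{i}$-coded for every $i$.
\end{proposition}

\begin{proof}
\emph{Step 1: notation.} The two-dimensional torsion cosets in $Z$ have the form $\{\xi:\xi(v)=\zeta\}$, with $v$ primitive. By Lemma \ref{cosets} there are finitely many of them. Let $\mathcal{D}$ be the set of their directions $v$, one for each pair $\pm v$. Let $\Xi_{v}$ be the set of roots of unity $\zeta$ that occur with $v$. It is closed under conjugation. Choose $M$ such that $\zeta^{M}=1$ for all of these roots.

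Let $Q_{v}$ be the spectral projection on $\{\xi:\xi(v)\in\Xi_{v}\}$, and let $\Pi_{v}$ be the conditional expectation on the $Mv$-invariant functions. Both preserve bounded real functions, and $Q_{v}=Q_{v}\Pi_{v}$.

Call a function \emph{planar} if it is a finite sum of bounded functions, each invariant under a subgroup of rank two. For every tiling function $a$,
\begin{equation}\label{planar}
a-\sum_{w\in\mathcal{D}}Q_{w}a\quad\text{and}\quad\Pi_{v}a-Q_{v}a\quad\text{are planar.}
\end{equation}
Indeed, after subtracting $k/|F|$, the first function has spectrum in the lower-dimensional cosets of $Z$ and the intersections of its two-dimensional cosets. The second has spectrum in the intersections of $Z$ with those cosets $\{\xi(v)=\zeta\}$, $\zeta^{M}=1$, that are not contained in $Z$. In both cases we get finitely many torsion cosets inside $Z$, of dimension at most one, and Lemma \ref{decomp} applies.

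For $v\in\mathcal{D}$ fix a linear form $\lambda:\Z^{3}\rightarrow\Z$ with $\lambda(v)=1$. Then $\lambda(z)$ is defined modulo $M$. The \emph{line vector} of an $Mv$-invariant real function $f$ is
\[
\vec{f}:X\rightarrow\R^{\Z/M},\qquad\vec{f}_{j}(x):=f\big(T^{(j-\lambda(z(x)))v}x\big).
\]
It is $v$-invariant, and $f=\vec{f}_{\lambda(z)}$. Taking line vectors commutes with $T^{h}$ for $h\in M\Z^{3}$. On line vectors, $Q_{v}$ acts as the orthogonal projection on the space $E_{v}$ of real vectors in the span of the $(\zeta^{j})_{j}$, $\zeta\in\Xi_{v}$.

If $f$ is planar and $Mv$-invariant, then $\vec{f}$ is $\Z v$-coded. To see this, apply $\Pi_{v}$ to each summand of $f$. The result is invariant under $Mv$ and under some $h\in M\Z^{3}$ not parallel to $v$. Its line vector is then invariant under $v$ and $h$.

\emph{Step 2: changing a tiling function in one direction.} Let $a$ be a tiling function, $v\in\mathcal{D}$ and $\Phi:=\Pi_{v}a$. Then $\vec{\Phi}$ takes values in $[0,1]^{M}$.

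By (\ref{planar}), $a-\Phi$ is a finite sum of functions, each invariant under some $h_{j}\in M\Z^{3}$ not parallel to $v$. As $a$ is integer valued, so is $\Delta_{h_{1}}\cdots\Delta_{h_{s}}\Phi$. We apply Lemma \ref{split} to each coordinate of $\vec{\Phi}$ modulo one. After extending the system, $\vec{\Phi}\bmod\Z^{M}$ is a sum of $v$-invariant hyperplane fields whose hyperplanes contain $v$. The projection of $\vec{\Phi}$ on $E_{v}^{\perp}$ is the line vector of $\Pi_{v}a-Q_{v}a$, so it is $\Z v$-coded by (\ref{planar}).

These two pieces of information determine the finite non-empty set
\[
\big(\vec{\Phi}+(E_{v}\cap\Z^{M})\big)\cap\lbrack0,1]^{M}.
\]
Its lexicographically least element $\vec{\Psi}$ is therefore $\Z v$-coded. Let $\delta$ be the function with line vector $\vec{\Psi}-\vec{\Phi}$. It takes values in $\{-1,0,1\}$. Where $\delta=1$ we have $\Phi=0$, and so $a=0$. Where $\delta=-1$ we have $\Phi=1$, and so $a=1$. Hence $a':=a+\delta$ takes values in $\{0,1\}$. Since $\delta=Q_{v}\delta$ has spectrum in $Z$, the function $a'$ is again a tiling function.

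The line vector of $Q_{v}a'$ is the projection of $\vec{\Psi}$ on $E_{v}$, so it is $\Z v$-coded. For any other $w\in\mathcal{D}$, the function $Q_{w}a'-Q_{w}a=Q_{w}\delta$ is invariant under $Mv$ and $Mw$, so it is planar. Thus if the line vector of $Q_{w}a$ was $\Z w$-coded, so is that of $Q_{w}a'$.

\emph{Step 3: conclusion.} We carry out Step 2 once for each $v\in\mathcal{D}$. This gives a tiling function $a$ for which the line vector of every $Q_{v}a$ is $\Z v$-coded. Expanding this vector in the basis $(\zeta^{j})_{j}$ gives
\[
Q_{v}a=\sum_{\zeta\in\Xi_{v}}c_{v,\zeta}\,\zeta^{\lambda(z)}
\]
with $\Z v$-coded coefficients. These terms have the required form.

As seen in Step 1, the remainder $a-k/|F|-\sum_{v}Q_{v}a$ has spectrum in finitely many torsion cosets $C(V_{i},\chi_{i})\subset Z$ with $V_{i}$ of rank two or three. Lemma \ref{decomp} writes it as $\sum c_{i}\chi_{i}(z)$ with $c_{i}$ bounded and $V_{i}$-invariant. If $V_{i}$ has rank two, then $c_{i}$ is itself a $V_{i}$-field. If it has rank three, then $c_{i}$ is constant by ergodicity.
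\end{proof}

\section{Topological results}\label{topological}

\subsection{Homothetic sets}

Let $C$ be a compact metric space. On $C^{\Z^{d}}$ we have the shifts $(S^{b}y)_{n}=y_{b+n}$ and the dilations $(D_{r}y)_{n}=y_{rn}$, $r\geq1$.

\begin{definition}
A closed set $Y\subset C^{\Z^{d}}$ is \textbf{homothetic} if it is invariant under all shifts and all dilations.
\end{definition}

\begin{definition}
Let $P\cong\Z^{d-1}$ be a hyperplane and $\mathcal{G}\subset C^{P}$ a homothetic set. A configuration $\kappa\in\Prob(C)^{\Z^{d}}$ is \textbf{$\mathcal{G}$-realizable} if for every $b\in\Z^{d}$ there is a probability measure on $\mathcal{G}$ whose marginal at each $n\in P$ is $\kappa_{b+n}$.
\end{definition}

\begin{lemma}\label{realizable}
The $\mathcal{G}$-realizable configurations form a homothetic set.
\end{lemma}

\begin{proof}
The set is clearly shift invariant, and it is closed because $\Prob(\mathcal{G})$ is compact. To realize $D_{r}\kappa$ at $b$, take the measure that realizes $\kappa$ at $rb$ and push it forward by $D_{r}$.
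\end{proof}

\subsection{Polynomial orbits}

A \textbf{nilmanifold} is a quotient $L/\Lambda$, where $L$ is a connected and simply connected nilpotent Lie group and $\Lambda$ is a discrete cocompact subgroup. A map $g:\Z^{d}\rightarrow L$ has degree at most $D$ if $\log g$ is a polynomial map of degree at most $D$. In this case $(g(n)\Lambda)_{n}$ is an \textbf{orbit} of degree at most $D$. A set of orbits has \textbf{bounded degree} if one $D$ works for all of them. By the Baker--Campbell--Hausdorff formula, the degree of a product is bounded in terms of $L$ and the degrees of the factors.

The next two lemmas are standard (see \cite{Le,GrT}).

\begin{lemma}\label{closure}
Every set of orbits of bounded degree is contained in a homothetic set of orbits of bounded degree.
\end{lemma}

\begin{proof}
The set of all orbits of degree at most $D$ is invariant under shifts and dilations. So it is enough to show that its closure has bounded degree.

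Let $L_{j}$ be the lower central series, with Lie algebras $\mathfrak{l}_{j}$. Take $\gamma\in\Lambda\cap L_{j}$ and an integer valued polynomial $e(n)$. Multiplying $g(n)$ on the right by $\gamma^{e(n)}$ does not change the orbit, and it adds $e(n)\log\gamma$ to $\log g(n)$ modulo $\mathfrak{l}_{j+1}$. The elements $\log\gamma$ span $\mathfrak{l}_{j}/\mathfrak{l}_{j+1}$. Doing this for $j=1,2,\dots$ in turn, we represent each orbit by a map $g$ for which both the degree and the coefficients of $\log g$ are bounded in terms of $L$, $\Lambda$, $d$ and $D$. These maps form a compact set.
\end{proof}

If $L$ is non-trivial, there is a continuous homomorphism $\eta:L\rightarrow\R$ with $\eta(\Lambda)=\Z$. It induces a map $\overline{\eta}:L/\Lambda\rightarrow\T$, which sends orbits of degree at most $D$ to polynomials of degree at most $D$.

\begin{lemma}\label{fibre}
Let $L':=\ker\eta$. Each fibre of $\overline{\eta}$ is homeomorphic to the nilmanifold $L'/(\Lambda\cap L')$. The homeomorphism can be chosen to send any set of orbits of bounded degree lying in the fibre to a set of orbits of bounded degree.
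\end{lemma}

\begin{proof}
The fibre is $uL'\Lambda/\Lambda$ for some $u\in L$, and we use multiplication by $u^{-1}$. Choose $\gamma\in\Lambda$ with $\eta(\gamma)=1$. If the orbit of $g$ lies in the fibre, then $e(n):=\eta(u^{-1}g(n))$ is an integer valued polynomial. The map $u^{-1}g(n)\gamma^{-e(n)}$ takes values in $L'$, has bounded degree, and represents the translated orbit.
\end{proof}

\begin{lemma}\label{weyl}
Let $\alpha\in\T^{J}$ and $j\geq1$. There are positive integers $r_{i}\equiv1\pmod{i!}$ such that $r_{i}^{j}\alpha$ converges to a point of finite order.
\end{lemma}

\begin{proof}
The closed subgroup generated by $\alpha$ is the product of a finite group and a subtorus $H$. So $\alpha=\alpha_{0}+\alpha_{1}$, where $\alpha_{0}$ has finite order and $\alpha_{1}$ generates a dense subgroup of $H$. By Weyl's theorem, $r^{j}\alpha_{1}$ is equidistributed in $H$ as $r$ runs over any arithmetic progression. Choose $r_{i}\equiv1\pmod{i!}$ with $r_{i}^{j}\alpha_{1}\rightarrow0$. Then $r_{i}^{j}\alpha\rightarrow\alpha_{0}$.
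\end{proof}

\section{Measure theoretic and topological results}\label{hybrid}

\subsection{Extreme profiles}

In this subsection $Y\subset C^{\Z^{d}}$ is a non-empty homothetic set. We let $\Z^{d}$ act on $\Omega:=K\times Y$ by $T^{n}(z,y)=(z+n,S^{n}y)$.

\begin{definition}
The \textbf{profile} of an invariant probability measure on $\Omega$ is the distribution of $(z,y_{0})$. We denote the set of profiles by $\mathcal{P}$.
\end{definition}

The set $\mathcal{P}\subset\Prob(K\times C)$ is compact, convex and metrizable. The first marginal of every profile is $m$.

Fix an extreme point $\phi$ of $\mathcal{P}$. If a probability measure $\nu$ on $\Omega$ is invariant under $N\Z^{d}$, then
\[
\overline{\nu}:=N^{-d}\sum_{b\in\lbrack0,N)^{d}}T_{\ast}^{b}\nu
\]
is invariant. Let $\mathcal{F}$ be the set of all such $\nu$, for all $N$, for which $\overline{\nu}$ has profile $\phi$. Extremality gives the following property.

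\medskip\noindent$(\ast)$ If $\nu\in\mathcal{F}$ is an average of $N\Z^{d}$-invariant probability measures, then almost all of them belong to $\mathcal{F}$.\medskip

Fix also a continuous $f:C\rightarrow\R$. Let $\overline{f}(z)$ be its conditional expectation given $z$ under $\phi$, and put
\[
G(z,y):=f(y_{0})-\overline{f}(z).
\]
The next lemma says that over an extreme profile $G$ cannot correlate with polynomial orbits.

\begin{lemma}\label{nocorr}
Let $L/\Lambda$ be a nilmanifold and $N\geq1$. Let $\rho$ be a probability measure on the triples $(z,y,\omega)\in\Omega\times(L/\Lambda)^{\Z^{d}}$ such that:

$\cdot$ $\rho$ is invariant under $T^{Nn}\times S^{n}$ for all $n\in\Z^{d}$;

$\cdot$ the marginal $\nu$ of $\rho$ on $\Omega$ belongs to $\mathcal{F}$;

$\cdot$ $\omega$ lies almost surely in a set of orbits of bounded degree.

\noindent Then $\int G(z,y)\,\psi(\omega_{0})\,d\rho=0$ for every continuous $\psi$.
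\end{lemma}

\begin{proof}
We call a measure with these three properties \emph{admissible}. By Lemma \ref{closure} we may take the set of orbits to be homothetic. We use two operations.

(a) \emph{Ergodic decomposition.} By $(\ast)$, almost every ergodic component of an admissible measure is admissible. So it is enough to prove the lemma for the components.

(b) \emph{Dilation.} Let $r_{i}\equiv1\pmod{i!}$, and let $\rho_{i}$ be the image of $\rho$ under
\[
(z,y,\omega)\mapsto(z,D_{r_{i}}y,D_{r_{i}}\omega).
\]
Let $\rho'$ be a weak limit point of the $\rho_{i}$. The distribution of $(z,y_{0},\omega_{0})$ is the same under $\rho$, $\rho_{i}$ and $\rho'$, so the integral in the lemma does not change. We check that $\rho'$ is admissible.

The measure $\rho_{i}$ is invariant under $(z,y,\omega)\mapsto(z+r_{i}Nn,S^{Nn}y,S^{n}\omega)$. Since $r_{i}\rightarrow1$ in $\widehat{\Z}$, these maps converge uniformly to $T^{Nn}\times S^{n}$. So $\rho'$ is invariant. Next let $b\in\Z^{d}$ and let $i$ be large, so that $(r_{i}-1)b\in N\Z^{d}$. The distribution of $(z+b,y_{b})$ under $\rho_{i}$ is that of $(z+b,y_{r_{i}b})$ under $\nu$. By invariance this is the distribution of $(z+b-(r_{i}-1)b,y_{b})$ under $\nu$. In the limit, $(z+b,y_{b})$ has the same distribution under $\rho'$ as under $\nu$. Hence the marginal of $\rho'$ belongs to $\mathcal{F}$. The third property holds because the set of orbits is homothetic.

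\medskip We now use induction on $\dim L$. If $L$ is trivial, we must show that $\int G\,d\nu=0$. By $(\ast)$ we may condition on the class of $z$ modulo $N$, and so assume that $\nu$ is concentrated on $\{z\equiv c\pmod N\}$. Then $\nu$ is $N^{d}$ times the restriction of $\overline{\nu}$ to this set. The integral vanishes because $\overline{\nu}$ has profile $\phi$.

Let $L$ be non-trivial, take $\eta$ as in Lemma \ref{fibre}, and put $\pi(n):=\overline{\eta}(\omega_{n})$. This is a random $\T$-valued polynomial of bounded degree. We show, by a second induction on $j\geq0$, that the lemma holds for every admissible $\rho$ for which $B\pi$ almost surely has degree at most $j$, for some fixed integer $B\geq1$. For large $j$ this covers every $\rho$.

Let $j=0$. Then $\pi-\pi(0)$ is a polynomial of bounded degree with values in the finite group $B^{-1}\Z/\Z$. There are finitely many such polynomials and the shifts permute them. So they are all periodic under some $N'\Z^{d}$. Replace $\omega$ by $D_{N'}\omega$ and $N$ by $NN'$. This preserves admissibility and the integral, and now $\pi(n)$ does not depend on $n$. By (a) we may assume that its value is almost surely constant. Then $\omega$ lies in one fibre of $\overline{\eta}$. By Lemma \ref{fibre}, the induction on $\dim L$ applies.

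Let $j\geq1$. By (a) we may assume that $\rho$ is ergodic. The $j$-fold differences of $B\pi$ along the coordinate vectors do not depend on $n$. So they form an almost surely constant vector $\alpha\in\T^{J}$. Dilation by $r$ replaces $\alpha$ by $r^{j}\alpha$. Apply (b) with the sequence given by Lemma \ref{weyl}. Under $\rho'$ the polynomial $B\pi$ still has degree at most $j$, and its $j$-fold differences form a constant vector of some finite order $B'$. So $B'B\pi$ has degree at most $j-1$, and the induction on $j$ applies to $\rho'$.
\end{proof}

\begin{proposition}\label{rational}
Let $p_{i}:C\rightarrow L_{i}/\Lambda_{i}$, $i\geq1$, be continuous maps to nilmanifolds. Suppose that for each $i$ there is $N_{i}\geq1$ such that the configurations $(p_{i}(y_{N_{i}n}))_{n}$, $y\in Y$, are orbits of bounded degree. Let $\nu$ be an invariant probability measure on $\Omega$ under which $y_{0}$ is almost surely equal to a Borel function of $(p_{i}(y_{0}))_{i}$.

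Then there are a standard probability space $(U,\mathbb{P})$ and a measurable map $\sigma:U\times K\rightarrow C$ such that:

$1)$ $(\sigma(u,z+n))_{n}\in Y$ for almost every $(u,z)$;

$2)$ the distribution of $(z,\sigma(u,z))$ under $\mathbb{P}\times m$ is the profile of $\nu$.
\end{proposition}

\begin{proof}
Let $\phi$ be an extreme profile, and let $\nu_{\phi}$ be an invariant measure with this profile. Take a continuous $\psi:L_{i}/\Lambda_{i}\rightarrow\R$ and $f:=\psi\circ p_{i}$. We apply Lemma \ref{nocorr} to the distribution of $(z,y,(p_{i}(y_{N_{i}n}))_{n})$ under $\nu_{\phi}$. It gives
\[
\int G^{2}\,d\nu_{\phi}=\int G\,f(y_{0})\,d\nu_{\phi}=0.
\]
So under $\phi$ every $p_{i}(y_{0})$ is a function of $z$.

By Choquet's theorem, the profile of $\nu$ is the barycenter of a probability measure $\mathbb{P}$ on the set $U$ of extreme profiles. The Borel relation between $y_{0}$ and $(p_{i}(y_{0}))_{i}$ holds $\phi$-almost surely for $\mathbb{P}$-almost every $\phi$. Hence, under the measure $d\mathbb{P}(\phi)\,d\phi(z,y_{0})$, the variable $y_{0}$ equals a measurable function $\sigma(\phi,z)$. This gives $2)$. For almost every $\phi$, invariance gives $y_{n}=\sigma(\phi,z+n)$ for all $n$, $\nu_{\phi}$-almost surely. This gives $1)$.
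\end{proof}

\subsection{Limit periodic solutions of constraints on hyperplane fields}

We need the structure theorem for the nilfactor. The $\sigma$-algebras $\cZ(\Z^{d},\dots,\Z^{d})$ of an ergodic action are inverse limits of nilsystems. This is due to Host and Kra \cite{HK} and Ziegler \cite{Zi} for $d=1$, and to Griesmer \cite{Gr} for all $d$. The phase space of a nilsystem embeds in a nilmanifold of a connected and simply connected group, in such a way that the generators act by translations \cite{Le}. Together these results give the following statement.

\begin{theorem}\label{hk}
For every system $X$ there are measurable maps $p_{i}:X\rightarrow L_{i}/\Lambda_{i}$, $i\geq1$, to nilmanifolds, that generate $\cN$. For each $i$, the configurations $(p_{i}(T^{n}x))_{n}$, with $x$ in a set of full measure, are orbits of bounded degree.
\end{theorem}

\begin{theorem}\label{fields}
Let $X$ be a $\Z^{d}$-system, $d\geq2$. For each $P$ in a finite set of hyperplanes, let $\theta_{P}:X\rightarrow\T^{l_{P}}$ be a $P$-field. Let $R\subset K\times\prod_{P}\T^{l_{P}}$ be a Borel set such that $(z,(\theta_{P})_{P})\in R$ almost everywhere.

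Then there are measurable maps $f_{P}:K\rightarrow\T^{l_{P}}$ such that:

$1)$ $(z,(f_{P}(z))_{P})\in R$ for almost every $z\in K$;

$2)$ if a coordinate of $\theta_{P}$ is invariant under some $h\in P$, then the same coordinate of $f_{P}$ is invariant under $h$.
\end{theorem}

\begin{proof}
Choose $N,D$ that work for all the fields. Let $\mathcal{G}_{P}$ be the set of maps $P\rightarrow\T^{l_{P}}$ whose $D$-fold differences along $NP$ vanish, and whose coordinates have the invariances listed in $2)$. This is a homothetic set, and $(\theta_{P}(T^{n}x))_{n\in P}\in\mathcal{G}_{P}$ for almost every $x$.

\emph{Step 1: we replace the fields by their conditional distributions.} Let $\kappa^{P}(x)\in\Prob(\T^{l_{P}})$ be the distribution of $\theta_{P}$ given $\cN$. Let $R_{z}$ be the section of $R$ over $z$. Since $z$ is $\cN$-measurable, Proposition \ref{indep} gives
\begin{equation}\label{product}
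\Big(\bigotimes_{P}\kappa^{P}\Big)(R_{z})=1
\end{equation}
almost everywhere. For almost every $x$ the configuration $(\kappa^{P}(T^{n}x))_{n}$ is $\mathcal{G}_{P}$-realizable. Indeed, at $b$ we can use the conditional distribution of $(\theta_{P}\circ T^{b+n})_{n\in P}$ given $\cN$.

\emph{Step 2: we make these distributions functions on $K$.} Take the maps $p_{i}$ of Theorem \ref{hk}, and let
\[
C:=\prod_{P}\Prob(\T^{l_{P}})\times\prod_{i}L_{i}/\Lambda_{i}.
\]
Let $Y\subset C^{\Z^{d}}$ consist of the configurations whose $P$-th component is $\mathcal{G}_{P}$-realizable for every $P$, and whose $i$-th component lies in the homothetic set given by Lemma \ref{closure} for the orbits of $p_{i}$, for every $i$. By Lemma \ref{realizable}, $Y$ is homothetic.

Reading $((\kappa^{P})_{P},(p_{i})_{i})$ along orbits of $X$ gives an invariant measure on $K\times Y$. Each $\kappa^{P}$ is a Borel function of $(p_{i})_{i}$, so Proposition \ref{rational} applies. Condition (\ref{product}) is a Borel condition on $(z,y_{0})$, so it holds for $(z,\sigma(u,z))$ almost surely. Fix a typical $u$. We obtain measurable maps $K\rightarrow\Prob(\T^{l_{P}})$, which we again call $\kappa^{P}$. For almost every $z$ they satisfy (\ref{product}), and $(\kappa^{P}(z+n))_{n}$ is $\mathcal{G}_{P}$-realizable.

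\emph{Step 3: we sample each direction separately.} Fix $P$. We construct a measurable map $g_{P}:[0,1]\times K\rightarrow\T^{l_{P}}$ with two properties. For almost every $t$, the map $g_{P}(t,\cdot)$ has the invariances in $2)$. For almost every $z$, the distribution of $g_{P}(\cdot,z)$ under Lebesgue measure is $\kappa^{P}(z)$.

Let $\tau$ be the measure $dm(z)\,\kappa^{P}(z)$ on $K\times\T^{l_{P}}$. Consider the probability measures on the pairs $(z,p)\in K\times\mathcal{G}_{P}$ under which $(z+n,p(n))$ has distribution $\tau$ for every $n\in P$. They form a compact convex set, invariant under the action of $P$. This set is not empty. Indeed, the map that sends a measure on $\mathcal{G}_{P}$ to its family of marginals is continuous on a compact metric space, so it has a Borel right inverse on its image, and we can realize $(\kappa^{P}(z+n))_{n\in P}$ measurably in $z$. By the Markov--Kakutani theorem the set contains a $P$-invariant measure $\nu$.

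Choose a basis of $\Z^{d}$ in which $P=\Z^{d-1}\times\{0\}$, and write $z=(w,s)\in K_{d-1}\times\widehat{\Z}$. Let $Y'$ be the set of configurations $(s,p(n))_{n\in P}$ with $s\in\widehat{\Z}$ and $p\in\mathcal{G}_{P}$. It is homothetic, and $\nu$ is an invariant measure on $K_{d-1}\times Y'$. The restriction of $p$ to $NP$ is a polynomial of bounded degree, and the characters of $s$ give constant orbits in $\T$. These maps determine the letter $(s,p(0))$. So Proposition \ref{rational} applies in dimension $d-1$.

It gives a map $(u,w)\mapsto(s(u,w),p(u,w))$. The first component is constant along orbits in $K_{d-1}$, so by ergodicity it depends only on $u$. The second component has the invariances in $2)$, as a function of $w$. The triple $(w,s(u),p(u,w))$ has distribution $\tau$.

Disintegrate $\mathbb{P}$ over $s(u)$, which is Haar distributed. This yields a measurable $\Theta:[0,1]\times\widehat{\Z}\rightarrow U$ such that, for $t$ and $s$ independent and uniform, $(\Theta(t,s),s)$ is distributed as $(u,s(u))$. The map
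\[
g_{P}(t,(w,s)):=p(\Theta(t,s),w)
\]
has both of the required properties.

\emph{Step 4: conclusion.} Choose the numbers $t_{P}\in\lbrack0,1]$ independently. For almost every $z$, the tuple $(g_{P}(t_{P},z))_{P}$ has distribution $\bigotimes_{P}\kappa^{P}(z)$, so by (\ref{product}) it lies in $R_{z}$ almost surely. By Fubini's theorem, for almost every choice of the $t_{P}$ the maps $f_{P}:=g_{P}(t_{P},\cdot)$ satisfy $1)$ and $2)$.
\end{proof}

\subsection{Measurable tilings of the profinite completion}

\begin{theorem}\label{main}
Let $\G$ be $\Z^{3}$, or $\Z^{2}\times G_{0}$ with $G_{0}$ a finite abelian group. Let $\overline{\G}$ be its profinite completion, that is, $\widehat{\Z}^{3}$ or $\widehat{\Z}^{2}\times G_{0}$. For a finite $F\subset\G$ and $k\geq1$, the following are equivalent:

$1)$ $F$ has a tiling of level $k$ in $\G$.

$2)$ There is a measurable set $W\subset\overline{\G}$ such that $\sum_{n\in F}1_{W}(z-n)=k$ for almost every $z\in\overline{\G}$.
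\end{theorem}

\begin{proof}
$2)\Rightarrow1)$ For almost every $z$ the identity holds at every point of $z+\G$. Then $\{n\in\G:z+n\in W\}$ is a tiling.

$1)\Rightarrow2)$ for $\G=\Z^{3}$. Take the tiling function (\ref{form}) of Proposition \ref{structure}. Each $c_{i}$ is a bounded Borel function of finitely many hyperplane fields. Collect all the fields that have the same hyperplane $P$ into one field $\theta_{P}$. Let $R$ be the Borel set of values of $(z,(\theta_{P})_{P})$ for which the right side of (\ref{form}) equals $0$ or $1$.

Apply Theorem \ref{fields}, and let $c_{i}'$ be the function on $K$ obtained by substituting $f_{P}$ for $\theta_{P}$ in $c_{i}$. By part $2)$ of that theorem, $c_{i}'$ is $V_{i}$-invariant. By part $1)$, the function
\[
a'(z):=\frac{k}{|F|}+\sum_{i}c_{i}'(z)\chi_{i}(z)
\]
is almost everywhere the indicator of a set $W$. Lemma \ref{decomp}, applied to the system $K$, shows that $\sum_{n\in F}a'(z-n)=k$.

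$1)\Rightarrow2)$ for $\G=\Z^{2}\times G_{0}$. An ergodic measure for the action of $\Z^{2}$ on $K_{2}\times\Tile_{k}(F)$ gives a system $X$. Let $a:X\rightarrow\{0,1\}^{G_{0}}$ record the tiling on $\{0\}\times G_{0}$. For a character $\gamma$ of $G_{0}$, put
\[
a_{\gamma}:=\sum_{g\in G_{0}}\Big(a(g)-\frac{k}{|F|}\Big)\overline{\gamma(g)},\qquad\varphi_{\gamma}(n):=\sum_{g:\,(n,g)\in F}\overline{\gamma(g)}.
\]
By Fourier inversion on $G_{0}$, the tiling equation is equivalent to
\begin{equation}\label{fourier}
\sum_{n}\varphi_{\gamma}(n)\,a_{\gamma}\circ T^{-n}=0\quad\text{for every }\gamma.
\end{equation}
Let $q:=|F|!\,|G_{0}|$. By Lemma \ref{dilation}, the identity (\ref{fourier}) also holds with $T^{-rn}$ in place of $T^{-n}$ when $r\equiv1\pmod q$. So if $\varphi_{\gamma}\neq0$, Lemmas \ref{cosets} and \ref{decomp} give
\[
a_{\gamma}=\sum_{i}c_{\gamma,i}\,\chi_{\gamma,i}(z).
\]
Here $C(V_{\gamma,i},\chi_{\gamma,i})\subset Z(\varphi_{\gamma},q)$, the group $V_{\gamma,i}$ is non-zero, and $c_{\gamma,i}$ is bounded and $V_{\gamma,i}$-invariant. Each $c_{\gamma,i}$ is therefore a hyperplane field or a constant.

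Let $R$ be the condition that the fields lie in their ranges and that some vector in $\{0,1\}^{G_{0}}$ has the coefficient $\sum_{i}c_{\gamma,i}\chi_{\gamma,i}(z)$ at every $\gamma$ with $\varphi_{\gamma}\neq0$. Theorem \ref{fields} gives bounded $V_{\gamma,i}$-invariant functions on $K_{2}$ that satisfy $R$. Let $a'(z)$ be the lexicographically least vector that witnesses this. Then $a'$ satisfies (\ref{fourier}): by Lemma \ref{decomp} if $\varphi_{\gamma}\neq0$, and trivially otherwise. We take $W:=\{(z,g):a'(z)(g)=1\}$.
\end{proof}

\section{Relationship to results on quasicrystals and tilings}\label{final}

The set $W$ in Theorem \ref{main} is the window of a cut and project scheme with internal group $\overline{\G}$. The sets that it selects are
\[
A_{z}:=\{n\in\G:z+n\in W\}.
\]
We use $m$ also for the Haar probability measure of $\overline{\G}$.

\begin{corollary}\label{quasi}
Let $\G$ be as in Theorem \ref{main} and suppose that $\Tile_{k}(F)\neq\emptyset$.

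$1)$ $\Tile_{k}(F)$ carries an ergodic measure $\mu$ with discrete spectrum, all of whose eigenvalues have finite order. In particular it is $\mu$-mean equicontinuous.

$2)$ $\mu$-almost every tiling is limit periodic and has pure point diffraction.
\end{corollary}

\begin{proof}
Let $\mu$ be the image of $m$ under $z\mapsto A_{z}$. The resulting system is a factor of the rotation on $\overline{\G}$. This gives the first assertion of $1)$, and the second follows from \cite{GM}.

Choose clopen sets $W_{i}$ with $m(W\bigtriangleup W_{i})\rightarrow0$. They select periodic sets. By the pointwise ergodic theorem, for almost every $z$ these sets differ from $A_{z}$ on sets of density $m(W\bigtriangleup W_{i})$. The same theorem shows that the autocorrelation of $A_{z}$ at $n$ is
\[
m(W\cap(W-n))=\sum_{\chi}|\widehat{1_{W}}(\chi)|^{2}\chi(n).
\]
This is the Fourier transform of a purely atomic measure.
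\end{proof}

\begin{remark}
For $\G=\Z^{3}$ and $k=1$, the set $W$ can be chosen to depend only on the $p$-adic coordinates with $p$ dividing $|F|$. Indeed, at level one the dilation lemma holds for every $r$ prime to $|F|$ \cite{GT1}, so $\sum_{n\in F}1_{W}(z-rn)=1$ almost everywhere for these $r$. By continuity of translation in $L^{1}$, this extends to the element $r\in\widehat{\Z}$ that equals $1$ at the primes dividing $|F|$ and $0$ at the others. We can then fix the other coordinates of $z$ at a typical value. So the denominators of the Bragg peaks need only involve primes that divide $|F|$.
\end{remark}

\begin{remark}
Suppose that the solid $F+[0,1)^{3}$ tiles $\R^{3}$ by a set $\mathcal{T}$ of real translations. For almost every $x\in\R^{3}$, the set $\{-\lfloor x-t\rfloor:t\in\mathcal{T}\}$ is a tiling of $\Z^{3}$ by $F$. Hence every polycube that tiles space by translations tiles it along a Delone set with pure point diffraction.
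\end{remark}

\bigskip Corollary \ref{quasi} separates single tiles from general matching rules. Every factor of $\Tile_{k}(F)$ carries an invariant measure with discrete spectrum and eigenvalues of finite order. So, in these groups, the tilings by one tile cannot factor onto a non-trivial uniquely ergodic weakly mixing system, as Wang tilings can \cite{Mo}. Nor can they factor onto a minimal rotation of a torus. Thus no tile forces an irrational frequency as a continuous eigenvalue, and no tile keeps all of its tilings away from the periodic configurations in the way the tile sets of \cite{DRS} do. The limit periodic structure found in \cite{GT2} is therefore a feature of every tile of $\Z^{2}\times G_{0}$, and not only of that construction. In the other direction, \cite{GT2} and \cite{OA} show that $W$ cannot always be chosen clopen.

Measurable tilings by abelian group actions were studied in \cite{GGRT}, where a dilation lemma and a structure theorem are proved for a given measurable tiling. Theorem \ref{main} is an existence result for one particular action. For the general relation between pure point diffraction and almost periodicity in the mean, see \cite{LSS}.

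\bigskip Two limitations should be stated. First, our window is only measurable. The tilings $A_{z}$ have patch frequencies along centered cubes, but we do not prove that these frequencies are uniform, as the definition of a quasicrystalline Delone set in \cite{GM} requires. We obtain $\mu$-mean equicontinuity, and we make no claim of topological mean equicontinuity.

Second, we do not know whether Theorem \ref{main} holds in $\Z^{d}$ for $d\geq4$. It does hold, at level one, for every tile that has a tiling with $d-2$ independent periods: apply the theorem in the quotient by these periods and pull $W$ back. For a general tile, the method of Proposition \ref{structure} leads to fields that depend arbitrarily on $d-2$ variables. When $d\geq4$ these need not be independent over the nilfactor, so Proposition \ref{indep} would have to be replaced by a finer statement.

\begin{thebibliography}{99}

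\bibitem{Bh} S. Bhattacharya, Periodicity and decidability of tilings of $\Z^{2}$, \emph{Amer. J. Math.} 142 (2020), 255--266.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012), 731--764.

\bibitem{Fr} N. Frantzikinakis, The structure of strongly stationary systems, \emph{J. Anal. Math.} 93 (2004), 359--388.

\bibitem{GR} F. Garc\'{\i}a-Ramos, Weak forms of topological and measure-theoretical equicontinuity: relationships with discrete spectrum and sequence entropy, \emph{Ergodic Theory Dynam. Systems} 37 (2017), 1211--1237.

\bibitem{GM} F. Garc\'{\i}a-Ramos and B. Marcus, Mean sensitive, mean equicontinuous and almost periodic functions for dynamical systems, \emph{Discrete Contin. Dyn. Syst.} 39 (2019), 729--746.

\bibitem{GHSWY} E. Glasner, W. Huang, S. Shao, B. Weiss and X. Ye, Topological characteristic factors and nilsystems, \emph{J. Eur. Math. Soc.} 27 (2025).

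\bibitem{GGRT} J. Greb\'{\i}k, R. Greenfeld, V. Rozho\v{n} and T. Tao, Measurable tilings by abelian group actions, \emph{Int. Math. Res. Not.} (2023).

\bibitem{GrT} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.

\bibitem{GT1} R. Greenfeld and T. Tao, The structure of translational tilings in $\Z^{d}$, \emph{Discrete Anal.} 2021:16.

\bibitem{GT2} R. Greenfeld and T. Tao, A counterexample to the periodic tiling conjecture, \emph{Ann. of Math.} 200 (2024), 301--363.

\bibitem{GT3} R. Greenfeld and T. Tao, Undecidability of translational monotilings, arXiv:2309.09504.

\bibitem{Gr} J. Griesmer, \emph{Ergodic averages, correlation sequences, and sumsets}, Ph.D. thesis, Ohio State University, 2009.

\bibitem{Ho} B. Host, Ergodic seminorms for commuting transformations and applications, \emph{Studia Math.} 195 (2009), 31--49.

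\bibitem{HK} B. Host and B. Kra, Nonconventional ergodic averages and nilmanifolds, \emph{Ann. of Math.} 161 (2005), 397--488.

\bibitem{KS} J. Kari and M. Szabados, An algebraic geometric approach to Nivat's conjecture, \emph{Inform. and Comput.} 271 (2020), 104481.

\bibitem{LW} J. Lagarias and Y. Wang, Tiling the line with translates of one tile, \emph{Invent. Math.} 124 (1996), 341--365.

\bibitem{Le} A. Leibman, Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold, \emph{Ergodic Theory Dynam. Systems} 25 (2005), 201--213.

\bibitem{LSS} D. Lenz, T. Spindeler and N. Strungaru, Pure point diffraction and mean, Besicovitch and Weyl almost periodicity, arXiv:2006.10821.

\bibitem{Mo} S. Mozes, Tilings, substitution systems and dynamical systems generated by them, \emph{J. Anal. Math.} 53 (1989), 139--186.

\bibitem{OA} OpenAI, A translational tile with no fully periodic tiling in dimension three, preprint, September 2026, \texttt{github.com/openai/math}.

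\bibitem{TZ} T. Tao and T. Ziegler, Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors, \emph{Discrete Anal.} 2016:13.

\bibitem{Ti} R. Tijdeman, Decomposition of the integers as a direct sum of two subsets, in \emph{Number Theory (Paris, 1992--1993)}, London Math. Soc. Lecture Note Ser. 215, Cambridge University Press, 1995, 261--276.

\bibitem{Zi} T. Ziegler, Universal characteristic factors and Furstenberg averages, \emph{J. Amer. Math. Soc.} 20 (2007), 53--97.

\end{thebibliography}

\end{document}
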